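\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\diag}{diag}

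\begin{document}

\title{Thouless--Anderson--Palmer theory for all metastable states of the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Thouless--Anderson--Palmer (TAP) description of the Sherrington--Kirkpatrick model at any temperature and external field. We show that it holds for every metastable state, however small its Gibbs weight and however it depends on the disorder. The magnetization of the state solves the TAP equations and satisfies Plefka's condition, and its covariance matrix is the inverse of the TAP Hessian, to leading order in trace norm. As a consequence, Glauber dynamics produces an approximate TAP solution in a bounded number of sweeps from every starting configuration. For pure states we compute the limiting spectrum of the covariance matrix and prove the prediction of Bray and Moore that there are massless modes throughout the spin glass phase.
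\end{abstract}

\section{Introduction}

Thouless, Anderson and Palmer \cite{TAP} proposed to describe each state of the Sherrington--Kirkpatrick (SK) model by its vector of magnetizations. Their theory can be summarized as follows. Fix $\beta>0$. Let $J$ be a symmetric $N\times N$ matrix with zero diagonal whose entries $J_{ij}$, $i<j$, are independent centered Gaussians of variance $\beta^2/N$. Given a field $h\in\R^N$, the Gibbs measure on $\Sigma_N=\{-1,1\}^N$ and the local fields are
\[
\mu_N(\sigma)=\frac1{Z_N}\exp\Big(\frac12\,\sigma\cdot J\sigma+h\cdot\sigma\Big),\qquad y_i(\sigma)=h_i+(J\sigma)_i .
\]
For $m\in[-1,1]^N$ put $q(m)=|m|^2/N$ and $x(m)=h+Jm-\beta^2(1-q(m))m$. Three things are predicted of a state $\nu$ with mean $m$. First, $m$ nearly solves the TAP equations:
\begin{equation}\label{eq:tap}
e(m):=m-\tanh x(m)\approx0 .
\end{equation}
Second, it satisfies Plefka's condition \cite{Plefka}:
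\begin{equation}\label{eq:plefka}
\Pl(m):=\frac{\beta^2}N\sum_i(1-m_i^2)^2\le1 .
\end{equation}
Third, the covariance matrix of the spins under $\nu$, or susceptibility matrix, is
\begin{equation}\label{eq:susc}
\Cov(\nu)\approx\cH(m)^{-1},\qquad \cH(m):=\diag\Big(\frac1{1-m_i^2}\Big)+\beta^2(1-q(m))I-J .
\end{equation}
Up to a term of rank one, $-\cH$ is the Hessian of the TAP free energy. Bray and Moore \cite{BM} argued that the spectrum of $\cH(m)$ reaches zero at all temperatures in the spin glass phase, so that each pure state is critical. The theory is meant to apply beyond equilibrium as well, to metastable states of exponentially small Gibbs weight; see \cite{BK}.

Rigorous work has followed two lines. At high temperature one takes $\nu=\mu_N$. In this regime \eqref{eq:tap} was proved by Talagrand \cite{TalBook} and Chatterjee \cite{Chat}, and solutions were constructed by Bolthausen \cite{Bolt}. Forms of \eqref{eq:susc} were obtained in \cite{ABSY,EG,BSXY}, and the TAP approximation underlies the sampling algorithms of \cite{EMS,DLSS}. At low temperature one first decomposes $\mu_N$. Auffinger and Jagannath \cite{AJ} proved the TAP equation for one spin in the pure states of generic $p$-spin models whose Parisi measure has an atom at the top of its support; see also \cite{CT}. Chen and Panchenko \cite{CP} and Chen, Panchenko and Subag \cite{CPS} obtained TAP equations for pure states and their ancestors from a variational principle. Pei \cite{Pei} studies TAP states under upper deviations of the free energy.

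These results concern states that dominate a Gibbs measure. As far as we know, \eqref{eq:tap} has not been proved for general metastable states, and \eqref{eq:susc} has not been proved at low temperature for any state.

The goal of this paper is to prove all three predictions for every metastable state. Let $P_t=e^{tL}$ be the Glauber semigroup, in which each spin is resampled at rate one from its conditional law under $\mu_N$. Write $\bar P_T=T^{-1}\int_0^TP_u\,du$, and let $P_t\sigma\in[-1,1]^N$ be the mean configuration at time $t$ when the dynamics starts from $\sigma$. For a probability measure $\nu$ on $\Sigma_N$ let $m(\nu)$ be its mean, and set
\[
b_j=\nu(\sigma_j\mid\sigma_k,\,k\ne j),\qquad \df(\nu)=\frac1N\sum_j\nu\big((b_j-\tanh y_j)^2\big).
\]
Below, the field $h$ and the measure $\nu_N$ are random. They may depend on $J$ \emph{in any measurable way}, and on further randomness. We assume only that $|h|^2\le K_0N$ with probability tending to one, for some constant $K_0$.

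\begin{defn}
The sequence $\nu_N$ is \emph{locally stationary} if $\E\df(\nu_N)\to0$. It is a \emph{metastable state} if, in addition,
\begin{equation}\label{eq:erg}
\lim_{t\to\infty}\limsup_{N\to\infty}\frac1N\E\,\nu_N\big(|P_t\sigma-m(\nu_N)|^2\big)=0 .
\end{equation}
\end{defn}

Thus a metastable state has the right conditional law at most sites, and within it the dynamics forgets where it started. The first notion is a variant of that in \cite{LMRRW}. Neither condition involves the Gibbs weight of the state.

Since $\cH(m)$ may have small eigenvalues, we invert it through $G_\eta(m)=(\cH(m)-\ii\eta)^{-1}$, $\eta>0$. This extends continuously to the closed cube. We write $\|\cdot\|_{\tr}$ for the trace norm. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\beta>0$, let $\nu_N$ be a metastable state, and put $m=m(\nu_N)$. Then
\begin{equation}\label{eq:main1}
\frac1N|e(m)|^2\to0\qquad\text{and}\qquad(\Pl(m)-1)_+\to0
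\end{equation}
in probability. There is a constant $K=K(\beta)$ such that, for every $\eta\in(0,1]$,
\begin{equation}\label{eq:main2}
\limsup_{N\to\infty}\frac1N\E\big\|\Cov(\nu_N)-G_\eta(m)\big\|_{\tr}\le K\sqrt\eta .
\end{equation}
\end{thm}

Every locally stationary measure is close to a mixture of such states. Let $W$ be the Wasserstein distance for the Hamming metric divided by $N$.

\begin{thm}\label{thm:dec}
Let $\nu_N$ be locally stationary and draw $\sigma$ from $\nu_N$. Every subsequence has a further subsequence, with times $s_N\to\infty$, along which $\pi_N=\delta_\sigma\bar P_{s_N}$ is a metastable state,
\[
\E W(\nu_N\bar P_{s_N},\nu_N)\to0,\qquad\text{and}\qquad\lim_{t\to\infty}\limsup_N\frac1N\E|m(\pi_N)-P_t\sigma|^2=0 .
\]
\end{thm}

\begin{cor}\label{cor:dyn}
For every $\eps>0$ there is $T=T(\eps,\beta,K_0)$ such that, for large $N$, the following holds with probability at least $1-\eps$ over $J$. For every field with $|h|^2\le K_0N$ and every starting configuration, there is $t\le T$ with this property: if $\sigma$ is the position of Glauber dynamics at a uniform time in $[0,T]$, then with probability at least $1-\eps$,
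\[
|e(P_t\sigma)|^2\le\eps N\qquad\text{and}\qquad\Pl(P_t\sigma)\le1+\eps .
\]
\end{cor}

We now turn to equilibrium, with all $h_i$ equal to a constant $h\ge0$. Let $\zeta$ be the Parisi measure \cite{TalParisi,AC} and let $q_*$ be the largest point of its support. Let $\Phi$ and $X$ solve
\begin{gather*}
\partial_r\Phi=-\frac{\beta^2}2\big(\Phi_{xx}+\zeta([0,r])\Phi_x^2\big),\qquad\Phi(1,x)=\log2\cosh x,\\
dX_r=\beta^2\zeta([0,r])\Phi_x(r,X_r)\,dr+\beta\,dB_r,\qquad X_0=h .
\end{gather*}
Put $\chi_*=\sech^2X_{q_*}$. Let $\rho_*$ be the free additive convolution of the law of $\chi_*^{-1}+\beta^2(1-q_*)$ with the semicircle law of variance $\beta^2$. We call $\nu_N$ a \emph{pure state} if, in probability,
\[
\frac1N\KL(\nu_N\,|\,\mu_N)\to0\qquad\text{and}\qquad q(m(\nu_N))\to q_* ,
\]
where $\KL$ is relative entropy. This includes the Gibbs measure conditioned on a cluster of the kind used in \cite{AJ}.

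\begin{thm}\label{thm:pure}
Every pure state satisfies \eqref{eq:main1} and \eqref{eq:main2}. The empirical spectral distribution of $\Cov(\nu_N)$ converges weakly, in probability, to the law of $1/\lambda$ with $\lambda\sim\rho_*$. If $\beta^2\E\chi_*^2<1$, this law has bounded support. If $\beta^2\E\chi_*^2=1$, which is the case whenever $\zeta$ is not a point mass, then
\begin{equation}\label{eq:tail}
\rho_*(\lambda^{-1}>a)\sim\frac{2\,a^{-3/2}}{3\pi\beta^3\sqrt{\E\chi_*^3}}\qquad(a\to\infty),
\end{equation}
and the spin glass susceptibility $N^{-1}\sum_{i,j}\Cov(\nu_N)_{ij}^2$ tends to infinity in probability.
\end{thm}

We close this part of the introduction with some remarks.

\begin{rem}
Since $\nu_N$ and $h$ may be chosen after seeing $J$, Theorem~\ref{thm:main} is a statement about the worst state of a typical sample. At low temperature there are traps that hold the dynamics for an exponentially long time \cite{Sellke}, and the theorem covers the states inside them.
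\end{rem}

\begin{rem}
Pure states exist at all $\beta$ and $h$. The measure $\zeta$ has an atom at $q_*$ by \cite{Lop0,Loph}, and the overlap array converges to that of a Ruelle cascade, up to signs when $h=0$, by Aronow and Lopatto \cite{AL}. One may therefore condition $\mu_N$ on $\{\sigma:\sigma\cdot\sigma^1\ge N(q_*-\eps_N)\}$, where $\sigma^1$ is a Gibbs sample and $\eps_N\to0$ slowly. The proof of Theorem~\ref{thm:pure} also uses results from the preprints \cite{Lop0,Loph}, which we state where they are needed. The other results do not depend on these preprints, or on the Parisi formula.
\end{rem}

\begin{rem}
We treat only the SK model. We do not prove a converse, that is, we do not determine which solutions of \eqref{eq:tap} and \eqref{eq:plefka} are magnetizations of metastable states.
\end{rem}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

The cavity method treats the couplings of one spin as independent of the rest of the system. This is false for a state chosen after seeing $J$. What remains true is that a starting configuration carries only $N$ bits of information about $J$. In Section~\ref{sec:cavity} we add a small amount of noise to $J$ and use two logarithmic Sobolev inequalities to share this information among the rows of the matrix. A typical row is then close enough to being independent that events of very small probability stay rare. Controlling an adaptive choice by mutual information is a familiar idea in statistics \cite{RZ}. The point here is that the bound holds for one row conditionally on all the others.

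The only random input we need from this is the concentration of one quadratic form per site. In Section~\ref{sec:tap} we combine it with the approximate reversibility of Section~\ref{sec:rev} to obtain a Stein identity for the local field. The identity says that the field is Gaussian given the spin and the slowly varying quantities, and \eqref{eq:tap} follows. Stein's method was first used for the TAP equations in \cite{Chat}. A nonrigorous dynamical cavity method for equilibrium Glauber dynamics at and above the critical temperature appears in \cite{Szamel}.

Formally, \eqref{eq:susc} is the derivative of \eqref{eq:tap} in $h$. An approximate identity cannot be differentiated, but it can be integrated against a Gaussian perturbation of $h$. In Section~\ref{sec:response} we do this along Eldan's stochastic localization \cite{Eldan}, which preserves local stationarity. Here it matters that \eqref{eq:tap} is known for random fields. Plefka's condition then follows by taking traces. Pure states are treated in Section~\ref{sec:pure}.

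\section{Approximate reversibility}\label{sec:rev}

In this section we show that a locally stationary measure behaves like a reversible one on bounded time intervals, and we prove Theorem~\ref{thm:dec}.

\noindent\textbf{Note:} Through Section~\ref{sec:response} we work on the event that $\|J\|_{\op}\le3\beta$, $\max_{ij}|J_{ij}|\le N^{-1/3}$ and $|h|^2\le K_0N$. Its probability tends to one, and expectations are restricted to it. Constants $K$ do not depend on $N$, and $K_t$ is bounded for $t$ in bounded sets. We drop the index of $\nu_N$.

Let $\sigma^j$ be $\sigma$ with spin $j$ flipped, and put $\partial_jf=\sigma_j(f(\sigma)-f(\sigma^j))/2$. This function does not depend on $\sigma_j$. We have
\[
Lf=\sum_j(\tanh y_j-\sigma_j)\partial_jf,\qquad\partial_j(fg)=f\,\partial_jg+g(\sigma^j)\,\partial_jf .
\]
An \emph{array} is a random map $F:\Sigma_N\to\R^N$ with $|F|^2\le KN$ everywhere. Its Jacobian is $\nabla F=(\partial_jF_i)_{ij}$. We call $F$ \emph{regular} if $\|\nabla F\|_{\op}\le K$, and \emph{tame} if $|\nabla F_i|\le K$ for every $i$. A scalar function $\Theta$ is \emph{macroscopic} if $|\Theta|\le K$ and $|\nabla\Theta|\le K/\sqrt N$. We identify it with the regular array whose entries all equal $\Theta$. Products of arrays are taken entrywise. Set $R(F,G)=F\cdot G/N$ and
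\[
[F,G]=\E\,\nu(R(F,G)),\qquad\cE(F,G)=\frac1N\sum_{i,j}\E\,\nu\big((1-b_j^2)\,\partial_jF_i\,\partial_jG_i\big).
\]
We write $\|F\|^2=[F,F]$ and $\cE(F)=\cE(F,F)$.

\begin{lem}\label{lem:reg}
Let $F$ and $G$ be regular and let $\Theta$ be macroscopic.
\begin{enumerate}
\item The arrays $\sigma$, $y$, $P_tF$ and $\Theta F$ are regular. So is $(\phi(F^1_i,\dots,F^k_i))_i$, if the $F^l$ are regular and $\phi$ is bounded with bounded first and second derivatives. Also $R(F,G)$ is macroscopic, and $F$ is $K$-Lipschitz for the Euclidean norm.
\item Let $\tilde P_t$ be the semigroup of other couplings and fields obeying the same bound on the operator norm. If the two vectors of local fields differ by at most $d$ in Euclidean norm, then $|P_tF-\tilde P_tF|\le K_td$.
\end{enumerate}
\end{lem}

\begin{proof}
For $P_tF$, apply Lemma~\ref{lem:grad} to the functions $a\cdot F$, $a\in\R^N$. For $\phi$, the Taylor remainder in the Jacobian has entries at most $K\sum_l(\partial_jF_i^l)^2$. It has bounded row and column sums, and so bounded operator norm. The claims about $\Theta F$ and $R(F,G)$ follow from the product rule, since the columns of $\nabla F$ and $\nabla G$ have bounded norm. The Jacobian of the multilinear extension of $F$ is an average of the matrices $\nabla F(\sigma)$, which gives the Lipschitz bound. Item 2 follows from
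\[
P_tF-\tilde P_tF=\int_0^tP_u\big((\nabla\tilde P_{t-u}F)(\tanh y-\tanh\tilde y)\big)\,du.\qedhere
\]
\end{proof}

Put $w_j=\tanh y_j-b_j$. Conditioning on all spins but one gives
\begin{equation}\label{eq:ibp}
\nu\big((\sigma_j-b_j)f\big)=\nu\big((1-b_j^2)\,\partial_jf\big).
\end{equation}

\begin{lem}\label{lem:stat}
For every $\nu$ we have
\[
W(\nu P_t,\nu)\le K_t\sqrt{\df(\nu)},\qquad\df(\nu\bar P_T)\le\frac{2\KL(\nu\,|\,\mu_N)}{NT}\le\frac KT .
\]
\end{lem}

\begin{proof}
If $|\partial_j\Theta|\le1/N$ for all $j$, then $|\nu(LP_u\Theta)|=|\nu(w\cdot\nabla P_u\Theta)|\le K_u\sqrt{\df(\nu)}$ by Lemma~\ref{lem:grad}. Integrating in $u$ and using Kantorovich duality gives the first bound.

Let $f$ be the density of $\nu P_u$ with respect to $\mu_N$. The rate at which $\KL(\nu P_u\,|\,\mu_N)$ decreases is the sum over $j$ of the expected conditional covariances of $f$ and $\log f$ given $(\sigma_k)_{k\ne j}$. Each covariance dominates the conditional entropy of $f$. By Pinsker's inequality the rate is at least $N\df(\nu P_u)/2$. The function $\df$ is convex, because its $j$th term is the supremum of $\nu(2g(\sigma_j-\tanh y_j)-g^2)$ over $g$ not depending on $\sigma_j$. Averaging in $u$ gives the second bound, as $\mu_N(\sigma)\ge e^{-KN}$.
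\end{proof}

For the rest of the section $\nu$ is locally stationary. The errors $o(1)$ tend to zero as $N\to\infty$, uniformly for times in bounded sets.

\begin{lem}\label{lem:rev}
If $F$ is regular and $G$ is any array, then
\begin{equation}\label{eq:rev1}
[G,LF]=-\cE(F,G)+o(1).
\end{equation}
If $G$ is also regular and $\Theta$ is macroscopic, then
\begin{equation}\label{eq:rev2}
\|P_u(\Theta F)-\Theta P_uF\|=o(1),\qquad\|R(F,P_uG)-R(P_uF,G)\|=o(1).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:ibp}, $[G,LF]+\cE(F,G)=[G,(\nabla F)w]$, which is at most $K(\E\df(\nu))^{1/2}$ in absolute value. This proves \eqref{eq:rev1}. Differentiating $[P_{u-u'}F,P_{u'}G]$ in $u'$ then gives $[F,P_uG]=[P_uF,G]+o(1)$ for regular $G$.

The form $\cE$ is $O(1/N)$ on pairs of macroscopic functions. Hence, if $\sigma(u)$ denotes the dynamics started from $\nu$,
\[
\E\big(\Theta(\sigma(u))-\Theta(\sigma(0))\big)^2=\int_0^u\big([1,LP_{u'}\Theta^2]-2[\Theta,LP_{u'}\Theta]\big)\,du'=o(1).
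\]
This implies the first claim in \eqref{eq:rev2}. For the second, take $\Theta=R(F,P_uG)-R(P_uF,G)$. Then
\[
\|\Theta\|^2=[\Theta F,P_uG]-[\Theta P_uF,G]=[P_u(\Theta F)-\Theta P_uF,G]+o(1)=o(1).\qedhere
\]
\end{proof}

Define the macroscopic functions
\[
c_u=R(\sigma,P_u\sigma),\qquad r_u=-\beta^2\partial_uc_u=-\beta^2R(\sigma,P_uL\sigma),
\]
and put $C_N(u)=\E\,\nu(c_u)$. Note that $L\sigma=\tanh y-\sigma$ is regular and that $|r_u|\le2\beta^2$.

\begin{lem}\label{lem:corr}
Every subsequence has a further subsequence along which $C_N$ and $C_N'$ converge locally uniformly to a completely monotone function $C$ and its derivative. Along it,
\begin{gather}
\|P_t\sigma-P_s\sigma\|^2\to C(2t)+C(2s)-2C(t+s),\qquad\cE(P_s\sigma)\to-C'(2s),\label{eq:cauchy}\\
\|c_{2s}-q(P_s\sigma)\|\to0,\qquad\|(r_u)_-\|\to0 .\label{eq:macro}
\end{gather}
Moreover, for any array $G$,
\begin{equation}\label{eq:slow}
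|[G,\sigma-P_t\sigma]|\le K_t\,\cE(G)^{1/2}+o(1).
\end{equation}
\end{lem}

\begin{proof}
The derivative $C_N''(u)=[\sigma,LP_uL\sigma]$ is bounded by $K_u$, which gives compactness. By \eqref{eq:rev2}, $[P_t\sigma,P_s\sigma]\to C(t+s)$. So this kernel is positive semidefinite, and $C$ is completely monotone by the Bernstein--Widder theorem. Now \eqref{eq:cauchy} and the first part of \eqref{eq:macro} follow from Lemma~\ref{lem:rev}. Next let $\Theta=(r_u)_-$ and $F=P_{u/2}\sigma$. By Lemma~\ref{lem:rev} and the product rule,
\[
-\|\Theta\|^2=[\Theta,r_u]=\beta^2\cE(\Theta F,F)+o(1)\ge-o(1),
\]
since $\Theta\ge0$ and the term containing $\nabla\Theta$ is $O(N^{-1/2})$. Finally, the left side of \eqref{eq:slow} is $|\int_0^t\cE(P_u\sigma,G)\,du|+o(1)$.
\end{proof}

Since $C$ is monotone, convex and bounded, both limits in \eqref{eq:cauchy} vanish as $s,t\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
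Work along the subsequence of Lemma~\ref{lem:corr}. By Lemma~\ref{lem:stat}, $\pi_N$ is locally stationary for any $s_N\to\infty$. For fixed $t$ and $u$, Lemmas~\ref{lem:stat} and \ref{lem:corr} give
\[
\frac1N\E\big|(P_t\sigma)(\sigma(u))-(P_t\sigma)(\sigma(0))\big|^2\to2C(2t)-2C(2t+u)\le2\big(C(2t)-C(\infty)\big).
\]
If $s_N\to\infty$ slowly enough, then $\E W(\nu\bar P_{s_N},\nu)\to0$, and the displayed upper bound holds in the limit for $u$ uniform on $[0,s_N]$ and every $t$. The left side is then the variance of the vector $P_t\sigma$ under $\pi_N$ plus the squared distance from its mean to $(P_t\sigma)(\sigma(0))$, averaged and divided by $N$. That mean differs from $m(\pi_N)$ by at most $2t/s_N$ in each coordinate. Sending $t\to\infty$ proves \eqref{eq:erg} for $\pi_N$ and the last assertion.
\end{proof}

\section{A cavity coordinate for an arbitrary state}\label{sec:cavity}

In this section we show that, after a negligible change of the disorder and of $\nu$, a typical site can be treated as a cavity.

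Let $J_i$ be the $i$th row of $J$. Let $L^{(i)}$, $P^{(i)}_u$ and $y^{(i)}$ be the generator, semigroup and local fields obtained by setting row and column $i$ of $J$ to zero. Define
\[
z_i^u=P_u^{(i)}(J\sigma)_i=\sum_kJ_{ik}P^{(i)}_u\sigma_k,\qquad\kappa_i^u=\sum_j\sech^2(y_j)\,J_{ij}\,\partial_jz_i^u .
\]
The function $z_i^u$ does not depend on $\sigma_i$. The proof of Lemma~\ref{lem:reg}, item 2, applied to functions that do not depend on $\sigma_i$, gives
\begin{equation}\label{eq:cavclose}
\sum_{k\ne i}(P_u\sigma_k-P_u^{(i)}\sigma_k)^2\le K_u .
\end{equation}
By this and Lemma~\ref{lem:grad}, $z^u$ is a tame array and $|\kappa_i^u|\le K_u$. Since $y_j-y_j^{(i)}=J_{ij}\sigma_i$ for $j\ne i$, a Taylor expansion gives
\begin{equation}\label{eq:gen}
\partial_uz_i^u=L^{(i)}z_i^u=Lz_i^u-\sigma_i\kappa_i^u+O(K_uN^{-1/3}).
\end{equation}
The main result of this section is the following.

\begin{prop}\label{prop:cav}
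Let $\nu$ be locally stationary for $(J,h)$. On a larger probability space there is a triple $(\tilde J,\tilde h,\tilde\nu)$ such that $\tilde J$ has the law of $J$, $\tilde\nu$ is locally stationary for $(\tilde J,\tilde h)$, and
\[
\|\tilde J-J\|_{\op}\to0,\qquad|\tilde h-h|\to0,\qquad W(\tilde\nu,\nu)\to0
\]
in probability. With all objects defined from the new triple, the following hold.
\begin{enumerate}
\item If $F$ is regular and $G$ is tame, then $[F,LG]=-\cE(F,G)+o(1)$.
\item If $A$ is tame with uniformly bounded entries, then $[A,\kappa^u]=[A,r_u]+o(1)$ for each $u$.
\end{enumerate}
\end{prop}

The new triple is constructed as follows. Let $J'$ be a copy of $J$, independent of everything else, and put
\[
\tilde J=\sqrt{1-\tau}\,J+\sqrt\tau\,J',\qquad\tau=N^{-1/4}.
\]
Let $\tilde h$ be $h$ rounded to the lattice $N^{-1}\mathbb Z^N$, and set it to zero if $|h|^2>K_0N$. Then $\nu$ is locally stationary for $(\tilde J,\tilde h)$. Let $\tilde\nu$ be the law of the $(\tilde J,\tilde h)$ dynamics started from $\sigma(0)\sim\nu$ and stopped at a uniform time in $[0,T_N]$. Here $T_N\le\log N$ tends to infinity so slowly that $W(\tilde\nu,\nu)\to0$. This is possible by Lemma~\ref{lem:stat}, which also shows that $\tilde\nu$ is locally stationary.

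The variable $V=(\tilde h,\sigma(0))$ takes at most $e^{KN\log N}$ values, and it is independent of $\tilde J$ given $J$. The next lemma bounds what it reveals about a single row. Let $\tilde J_{-i}$ denote the entries outside row and column $i$.

\begin{lem}\label{lem:info}
The conditional mutual informations satisfy
\[
\sum_iI(V;\tilde J_i\mid\tilde J_{-i})\le\frac2\tau\,I(V;J)\le KN^{5/4}\log N .
\]
\end{lem}

\begin{proof}
Scale the independent entries to be standard Gaussian, with joint law $\gamma$. Given $V=v$, let $f$ be the density of $J$ with respect to $\gamma$. The density of $\tilde J$ is then $g=Uf$, where $U$ is the Ornstein--Uhlenbeck operator with correlation $\sqrt{1-\tau}$. Let $\Ent_i$ denote entropy with respect to the entries of row $i$. Apply the Gaussian logarithmic Sobolev inequality in each row. Every entry lies in two rows, so
\[
\sum_i\int\Ent_i(g)\,d\gamma\le\int\frac{|\nabla g|^2}g\,d\gamma\le\frac{2(1-\tau)}\tau\Ent_\gamma(f).
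\]
The last step is the integral of the reverse logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL},
\[
\frac{|\nabla Uf|^2}{Uf}\le\frac{2(1-\tau)}\tau\big(U(f\log f)-Uf\log Uf\big).
\]
Now average over $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cav}]
We drop the tildes. Since $\nu$ is an average over a time interval of length $T_N$, we have $|\nu(L\Theta)|\le2\sup|\Theta|/T_N$ for every function $\Theta$. Apply this to $\Theta=R(F,G)$, using
\[
L(F_iG_i)=F_iLG_i+G_iLF_i+2\sum_j(1-\sigma_j\tanh y_j)\,\partial_jF_i\,\partial_jG_i .
\]
The conditional mean of the weight $1-\sigma_j\tanh y_j$ is $1-b_j^2-b_jw_j$. The part containing $w$ contributes at most $KN^{-1}\E\,\nu(|w|\,\|\nabla G\|_{\HS})=o(1)$. Thus $[F,LG]+[G,LF]+2\cE(F,G)=o(1)$, and item 1 follows from \eqref{eq:rev1}.

We turn to item 2. For fixed $i$ consider the matrix
\[
M_{jk}=\sech^2(y_j^{(i)})\,\partial_jP_u^{(i)}\sigma_k,\qquad j,k\ne i .
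\]
It is a function of $h$, $J_{-i}$ and $(\sigma_k)_{k\ne i}$. If $\|J_{-i}\|_{\op}\le3\beta$, then $\|M\|_{\op}\le K_u$. Also $\kappa_i^u=J_i\cdot MJ_i+O(K_uN^{-1/3})$. Let $E_i$ be the event that $\|J_{-i}\|_{\op}\le3\beta$ and
\[
\big|J_i\cdot MJ_i-\beta^2N^{-1}\Tr M\big|>N^{-1/4}.
\]

Let $\mathbb P$ be the joint law of $V$, $J$, the uniform time and the trajectory up to $T_N$, and evaluate $M$ at the uniform time. We compare $\mathbb P$ with a law $\mathbb Q_i$ that differs in two ways. Under $\mathbb Q_i$ the row $J_i$ is independent of $(V,J_{-i})$, and the spins $j\ne i$ are updated with the fields $y^{(i)}_j$. Then $J_i$ is independent of $M$, and the Hanson--Wright inequality gives $\mathbb Q_i(E_i)\le2e^{-\sqrt N/K_u}$.

One update at a site $j\ne i$ contributes at most $J_{ij}^2/2$ to the relative entropy. By the chain rule,
\[
\KL(\mathbb P\,|\,\mathbb Q_i)\le I(V;J_i\mid J_{-i})+\beta^2T_N/2 .
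\]
The entropy inequality and Lemma~\ref{lem:info} now yield
\[
\frac1N\sum_i\mathbb P(E_i)\le\frac1N\sum_i\frac{\KL(\mathbb P\,|\,\mathbb Q_i)+\log2}{\log(1/\mathbb Q_i(E_i))}\le\frac{K_uN^{1/4}\log N}{\sqrt N}\to0 .
\]
Thus in $[A,\kappa^u]$ we may replace $\kappa_i^u$ by $\beta^2N^{-1}\Tr M$.

Write $f_j=P_u^{(i)}\sigma_j$, so that $|f_j|\le1$ and $|\partial_jf_j|\le1$. In $\Tr M$ we may replace $\sech^2y_j^{(i)}$ by $1-b_j^2$, at a cost $O(|w_j|+N^{-1/3})$ per term. By \eqref{eq:ibp} and the product rule,
\[
\nu\big(A_i(1-b_j^2)\partial_jf_j\big)=\nu\big(A_i(\sigma_j-\tanh y_j)f_j\big)+O\big(\nu(|w_j|+|\partial_jA_i|)\big).
\]
The errors vanish on averaging over $j$, because $A$ is tame. By \eqref{eq:cavclose} we conclude that $[A,\kappa^u]=-\beta^2[A,R(L\sigma,P_u\sigma)]+o(1)$. By \eqref{eq:rev2} this is $[A,r_u]+o(1)$.
\end{proof}

\section{TAP equations for local time averages}\label{sec:tap}

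In this section we identify the joint law of a spin and its local field under any locally stationary $\nu$. We work along a subsequence given by Lemma~\ref{lem:corr}. For $s>0$ put
\[
\hat m=P_s\sigma,\qquad\hat x=x(\hat m),\qquad\hat q=q(\hat m).
\]
Let $\omega=\omega_N$ be any uniformly bounded random variable that is a function of $(J,h,\nu)$. Draw $\sigma$ from $\nu$ and a site $i$ uniformly. The laws of $(\sigma_i,y_i,\hat m_i,\hat x_i,\hat q,\omega)$ have bounded second moments. Let $(\mathsf s,\mathsf y,\mathsf m,\mathsf x,\mathsf q,\mathsf w)$ be any limit point as $N\to\infty$ and then $s\to\infty$. Write $Z=(\mathsf m,\mathsf x,\mathsf q,\mathsf w)$ and $\mathsf v=\beta^2(1-\mathsf q)$.

\begin{thm}\label{thm:core}
We have $\mathsf m=\E[\mathsf s\mid Z]=\tanh\mathsf x$. Given $(\mathsf s,Z)$, the variable $\mathsf y$ is Gaussian with mean $\mathsf x+\mathsf v\mathsf s$ and variance $\mathsf v$. In particular,
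\begin{equation}\label{eq:core}
\lim_{s\to\infty}\limsup_N\|e(P_s\sigma)\|=0 .
\end{equation}
\end{thm}

By Lemma~\ref{lem:reg}, passing to the triple of Proposition~\ref{prop:cav} changes neither these limit points nor the function $C$. So we assume that both items of that proposition hold. We write $a\simeq a'$ if $a-a'$ vanishes as $N\to\infty$ and then $s\to\infty$.

Let $\theta$ and $\phi$ be smooth, bounded functions with bounded derivatives, and define the regular arrays
\[
\theta_i=\theta(\hat m_i,\hat x_i,\hat q,\omega),\qquad\psi_i=\theta_i\,\phi(\sigma_i,y_i),\qquad\psi_i'=\theta_i\,\partial_y\phi(\sigma_i,y_i).
\]
The vector $(\theta_i)$ is a Lipschitz function of $\hat m$, with a constant that does not depend on $s$ or $N$. By \eqref{eq:cauchy},
\begin{equation}\label{eq:theta}
\cE(\theta)\le K\cE(\hat m)\simeq0 .
\end{equation}
The theorem will follow from the next identity.

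\begin{lem}\label{lem:stein}
For each fixed $t$,
\[
\Big[\psi,\;J\sigma-JP_t\sigma+\int_0^tr_u\,P_{t-u}\sigma\,du\Big]\simeq\big[\psi'+\sigma\psi,\;\beta^2(1-c_t)\big].
\]
\end{lem}

\begin{proof}
We compute $[\psi,z^t]$ in two ways. By \eqref{eq:gen} and item 1 of Proposition~\ref{prop:cav},
\[
\frac d{du}[\psi,z^u]=-\cE(\psi,z^u)-[\sigma\psi,\kappa^u]+o(1).
\]
Expand $\partial_j\psi_i$ by the product rule. The terms containing $\partial_j\theta_i$ contribute at most $K_t\cE(\theta)^{1/2}\simeq0$ to $\cE(\psi,z^u)$. The term $j=i$ vanishes. For $j\ne i$ we have $\partial_j\phi(\sigma_i,y_i)=J_{ij}\partial_y\phi(\sigma_i,y_i)+O(J_{ij}^2)$. Replacing $1-b_j^2$ by $\sech^2y_j$ costs at most
\[
\frac KN\sum_{i,j}\E\,\nu\big(|w_j||J_{ij}||\partial_jz_i^u|\big)\le K_t\big(\E\df(\nu)\big)^{1/2}.
\]
Hence $\cE(\psi,z^u)\simeq[\psi',\kappa^u]$. We apply item 2 of Proposition~\ref{prop:cav} and integrate in $u$. Since $z^0=J\sigma$ and $\int_0^tr_u\,du=\beta^2(1-c_t)$, this gives
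\begin{equation}\label{eq:way1}
[\psi,J\sigma]-[\psi,z^t]\simeq[\psi'+\sigma\psi,\beta^2(1-c_t)].
\end{equation}

On the other hand, $P_u\psi$ is regular and $z^{t-u}$ is tame. By \eqref{eq:rev1}, \eqref{eq:gen} and both items of Proposition~\ref{prop:cav},
\begin{align*}
\frac d{du}[P_u\psi,z^{t-u}]&=[LP_u\psi,z^{t-u}]-[P_u\psi,Lz^{t-u}]+[\sigma P_u\psi,\kappa^{t-u}]+o(1)\\
&=[P_u\psi,r_{t-u}\sigma]+o(1).
\end{align*}
By \eqref{eq:rev2}, the last expression is $[\psi,r_{t-u}P_u\sigma]+o(1)$, and $[P_t\psi,J\sigma]=[\psi,JP_t\sigma]+o(1)$. Integrating, we get
\[
[\psi,z^t]=\Big[\psi,\;JP_t\sigma-\int_0^tr_u\,P_{t-u}\sigma\,du\Big]+o(1).
\]
Substitute this into \eqref{eq:way1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We send $t\to\infty$ in Lemma~\ref{lem:stein}, after $N$ and $s$. By \eqref{eq:cauchy} and \eqref{eq:macro}, both $\|P_t\sigma-\hat m\|$ and $\|c_t-\hat q\|$ vanish in this limit. For fixed $U<t$,
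\[
\Big|\Big[\psi,\int_0^tr_u(P_{t-u}\sigma-\hat m)\,du\Big]\Big|\le K\int_0^U\|P_{t-u}\sigma-\hat m\|\,du+K\int_U^t\E\,\nu(|r_u|)\,du .
\]
The first term vanishes in the limit. By \eqref{eq:macro}, the second is eventually at most $K(C(U)-C(\infty))$, which is small for large $U$. So the integral in the lemma may be replaced by $\beta^2(1-\hat q)\hat m$. Since $J\sigma-J\hat m+\beta^2(1-\hat q)\hat m=y-\hat x$, we obtain
\[
\E\Big[\theta(Z)\Big((\mathsf y-\mathsf x-\mathsf v\mathsf s)\,\phi(\mathsf s,\mathsf y)-\mathsf v\,\partial_y\phi(\mathsf s,\mathsf y)\Big)\Big]=0 .
\]
By Stein's characterization of the Gaussian law, $\mathsf y$ has the stated conditional distribution.

Next let $\phi$ depend on $y$ only. The function $y_i$ does not depend on $\sigma_i$. So \eqref{eq:ibp} with $j=i$, together with \eqref{eq:theta}, gives $[\psi,\sigma-\tanh y]\simeq0$. That is,
\[
\E[\mathsf s\mid\mathsf y,Z]=\tanh\mathsf y .
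\]
Similarly, \eqref{eq:slow} and \eqref{eq:theta} give $[\theta,\sigma-P_t\sigma]\simeq0$, and so $\E[\mathsf s\mid Z]=\mathsf m$.

Let $p_\pm$ be the conditional probabilities of $\mathsf s=\pm1$ given $Z$. If $\mathsf v>0$, Bayes' rule shows that the odds of $\mathsf s=1$ given $(\mathsf y,Z)$ are $(p_+/p_-)e^{2(\mathsf y-\mathsf x)}$. These odds equal $e^{2\mathsf y}$, so $p_+/p_-=e^{2\mathsf x}$ and $\mathsf m=\tanh\mathsf x$. If $\mathsf v=0$, then $\mathsf y=\mathsf x$ and the conclusion is immediate.
\end{proof}

\section{Linear response within a state}\label{sec:response}

In this section we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:dyn}. Let $\nu$ be a metastable state with mean $m$. The map $e$ is Lipschitz, so the first claim in \eqref{eq:main1} follows from \eqref{eq:core} and \eqref{eq:erg}.

For the covariance, fix $a\in(0,1]$ and $n\ge1$, and put $\delta=a/n$. Draw $\sigma$ from $\nu$, let $B$ be an independent Brownian motion in $\R^N$, and set
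\[
Y^k=k\delta\,\sigma+B_{k\delta},\qquad0\le k\le n .
\]
Let $\cF_k$ be generated by $(J,h,\nu)$ and $Y^0,\dots,Y^k$. Given $\cF_k$, the law of $\sigma$ is $\nu^k\propto e^{Y^k\cdot\sigma}\nu$. This measure is locally stationary for the field $h+Y^k$, because
\[
|\tanh(u+Y)-\tanh(u'+Y)|\le e^{2|Y|}|\tanh u-\tanh u'| .
\]
Let $P^k_t$ and $\cE_k$ be the corresponding semigroup and form. Put $m^k=P^k_s\sigma$, and let $x^k$ and $e^k$ be the values of $x(m^k)$ and $e(m^k)$ for the field $h+Y^k$. The norm $\|\cdot\|$ and the bracket $[\cdot,\cdot]$ now include the expectation over $B$. We pass to a subsequence along which Lemma~\ref{lem:corr} holds for every $k$. We write $A\lesssim A'$ if $\limsup_s\limsup_N(A-A')\le0$.

\begin{lem}\label{lem:loc}
For each $k$ we have $\|e^k\|\simeq0$ and $\|\E[\sigma-m^k\mid\cF_k]\|\simeq0$. Furthermore,
\[
\sum_{k<n}\|m^{k+1}-m^k\|^2\lesssim1\qquad\text{and}\qquad\|m^k-m\|\lesssim\eps(a),
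\]
where $\eps(a)$ does not depend on $n$ or $k$ and tends to zero with $a$.
\end{lem}

\begin{proof}
The first claim is \eqref{eq:core}. The second follows from $W(\nu^kP_s^k,\nu^k)\to0$.

Let $l\ge k$. In $\cE_l(m^k)$, the weight of $|\partial_jm^k|^2$ is the variance of $\sigma_j$ given the other spins and $\cF_l$. Further conditioning lowers the variance on average, and $\partial_jm^k$ is determined by the other spins and $\cF_k$. So $\cE_l(m^k)\le\cE_k(m^k)\simeq0$. By \eqref{eq:slow}, $[m^k,\sigma-P^l_t\sigma]\simeq0$ for each $t$. By \eqref{eq:cauchy}, it follows that $[m^k,\sigma-m^l]\simeq0$. Taking $l=k$ and $l=k+1$, we find
\[
\|m^{k+1}-m^k\|^2\simeq\|m^{k+1}\|^2-\|m^k\|^2,
\]
and the sum telescopes.

Finally, fix $t\le s$. Then $m^k-m=P^k_{s-t}(P^k_t\sigma-m)$. By Jensen's inequality, Lemma~\ref{lem:stat} and item 2 of Lemma~\ref{lem:reg},
\[
\|m^k-m\|\le\|P_t^k\sigma-m\|+o(1)\le\|P_t\sigma-m\|+K_t\sqrt a+o(1).
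\]
Optimize over $t$ and use \eqref{eq:erg}.
\end{proof}

Choose $k<n$ for which $\|m^{k+1}-m^k\|$ is smallest, and write $\Delta$ for increments from step $k$ to step $k+1$. Thus $\|\Delta m\|^2\lesssim\delta/a$. The increment $\Delta B$ is independent of the $\sigma$-field $\cG$ generated by $\cF_k$ and $\sigma$. Define the response matrix
\[
\Lambda=\frac1\delta\,\E\big[\Delta m\,\Delta B^{\mathsf T}\mid\cG\big].
\]
The next two lemmas compare it with the two sides of \eqref{eq:susc}.

\begin{lem}\label{lem:resp1}
We have $N^{-1}\E\big\|\E[\Lambda\mid\cF_0]-\Cov(\nu)\big\|_{\tr}\lesssim2\eps(a)$.
\end{lem}

\begin{proof}
Put $\Xi=\Delta Y-\delta m=\Delta B+\delta(\sigma-m)$, which is $\cF_{k+1}$-measurable. Both $m^k$ and $\sigma$ are independent of $\Delta B$. Therefore
\begin{align*}
\delta\,\E[\Lambda\mid\cF_0]&=\E[(m^{k+1}-\sigma)\Delta B^{\mathsf T}\mid\cF_0]\\
&=\E[(m^{k+1}-\sigma)\Xi^{\mathsf T}\mid\cF_0]+\delta\Cov(\nu)+\delta\,\E[(m-m^{k+1})(\sigma-m)^{\mathsf T}\mid\cF_0].
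\end{align*}
In the first term we condition on $\cF_{k+1}$. Now use $\|uv^{\mathsf T}\|_{\tr}=|u||v|$ and Lemma~\ref{lem:loc}.
\end{proof}

\begin{lem}\label{lem:resp2}
For $\eta\in(0,1]$, there is a bound
\[
\frac1N\E\|\Lambda-G_\eta(m^k)\|_{\tr}\lesssim\frac{K\delta^{1/4}}{\eta\,a^{3/4}}+\sqrt{\frac\eta a}.
\]
\end{lem}

\begin{proof}
Put $v^k=\beta^2(1-q(m^k))$, $D=\diag(1-(m_i^k)^2)$ and $\mathcal A=I+D(v^kI-J)=D\cH(m^k)$. We have $|\Delta v|\le2\beta^2|\Delta m|/\sqrt N$ and
\[
\Delta x=\Delta B+\delta\sigma+(J-v^kI)\Delta m-\Delta v\,m^k-\Delta v\,\Delta m .
\]
Define the remainder
\[
\varrho=\mathcal A\,\Delta m-D\,\Delta B+\Delta v\,Dm^k .
\]
Clearly $|\varrho|\le K(|\Delta m|+|\Delta B|)$. The remainder is of second order in $\ell^1$. Indeed, $\Delta m=\Delta e+\tanh(x^k+\Delta x)-\tanh x^k$ and $|\sech^2x^k_i-D_{ii}|\le2|e_i^k|$, so Taylor's theorem gives
\[
\sum_i|\varrho_i|\le K\big(\delta N+|\Delta m|^2+|\Delta B|^2+\sqrt N(|e^k|+|e^{k+1}|)\big).
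\]
By Lemma~\ref{lem:loc}, both $N^{-1}\sum_i\E|\varrho_i|$ and $N^{-1}\sum_i\E\varrho_i^2$ are $\lesssim K\delta/a$.

Multiply the definition of $\varrho$ by $\Delta B^{\mathsf T}/\delta$ and condition on $\cG$:
\[
\mathcal A\Lambda-D=\frac1\delta\,\E[\varrho\,\Delta B^{\mathsf T}\mid\cG]-\frac1\delta\,Dm^k\,\E[\Delta v\,\Delta B^{\mathsf T}\mid\cG].
\]
The last matrix has rank one and trace norm at most $\beta^2\sqrt{N/\delta}=o(N)$. The trace norm of any matrix is at most the sum of the Euclidean norms of its rows. For a unit vector $u$, H\"older's inequality gives
\[
\big|\E[\varrho_i\,u\cdot\Delta B\mid\cG]\big|\le2\sqrt\delta\;\E[|\varrho_i|^{4/3}\mid\cG]^{3/4}\le2\sqrt\delta\;\E[|\varrho_i|\mid\cG]^{1/2}\,\E[\varrho_i^2\mid\cG]^{1/4}.
\]
Summing over $i$ and applying H\"older's inequality again,
\begin{equation}\label{eq:lin}
\frac1N\E\|\mathcal A\Lambda-D\|_{\tr}\lesssim K\delta^{-1/2}(\delta/a)^{3/4}.
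\end{equation}
By Bessel's inequality, we also have $N^{-1}\E\|\Lambda\|_{\HS}^2\le\|\Delta m\|^2/\delta\lesssim1/a$.

It remains to invert $\mathcal A$. With $G_\eta=G_\eta(m^k)=(\mathcal A-\ii\eta D)^{-1}D$,
\[
\Lambda-G_\eta=(\mathcal A-\ii\eta D)^{-1}(\mathcal A\Lambda-D)-\ii\eta\,G_\eta\Lambda .
\]
By Lemma~\ref{lem:hess}, the inverse has operator norm at most $K/\eta$, and $\|\eta G_\eta\|^2_{\HS}\le N(\eta+o(1))$. The claim follows from \eqref{eq:lin} and $\|G_\eta\Lambda\|_{\tr}\le\|G_\eta\|_{\HS}\|\Lambda\|_{\HS}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<\eta'<\eta\le1$. Use Lemma~\ref{lem:resp1}, and Lemma~\ref{lem:resp2} with $\eta'$. Then pass from $G_{\eta'}(m^k)$ to $G_\eta(m^k)$, and from there to $G_\eta(m)$, by Lemmas~\ref{lem:hess} and \ref{lem:loc}. The result is
\[
\limsup_N\frac1N\E\|\Cov(\nu)-G_\eta(m)\|_{\tr}\le2\eps(a)+\frac{K\delta^{1/4}}{\eta'a^{3/4}}+\sqrt{\frac{\eta'}a}+K\sqrt\eta+\frac{K\eps(a)}{\eta^2}.
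\]
This holds along the full sequence, since we could have started from any subsequence. Send $n\to\infty$, then $\eta'\to0$, then $a\to0$. This proves \eqref{eq:main2}, with a constant in front of $\sqrt\eta$ that comes from Lemma~\ref{lem:hess} and depends only on $\beta$.

Now take traces. We have $N^{-1}\Tr\Cov(\nu)=1-q(m)$. By Lemma~\ref{lem:hess},
\[
\frac1N\operatorname{Re}\Tr G_\eta(m)\le1-q(m)-\beta^{-2}(\Pl(m)-1)_++o(1).
\]
Hence $\limsup_N\E(\Pl(m)-1)_+\le K\sqrt\eta$ for every $\eta$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dyn}]
Suppose the claim fails for some $\eps$. Then for each integer $T$ there is $N_T\ge T$ such that, with probability more than $\eps$, some field $h$ and starting point $\sigma_0$ violate the property for all $t\le T$. Select such a pair for integer $t$ measurably, and put $\nu_{N_T}=\delta_{\sigma_0}\bar P_T$. This sequence is locally stationary by Lemma~\ref{lem:stat}. The maps $e$ and $\Pl$ are Lipschitz in the normalized Euclidean norm. So Theorems~\ref{thm:dec} and \ref{thm:main} give a fixed integer $t$, and arbitrarily large $T$, for which the overall probability that $P_t\sigma$ violates one of the two inequalities is less than $\eps^2$. This is a contradiction.
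\end{proof}

\section{Pure states and massless modes}\label{sec:pure}

In this section we prove Theorem~\ref{thm:pure}. The field is now a constant $h\ge0$.

Put $\Gamma(r)=\E\,\Phi_x(r,X_r)^2$. This is a $C^1$ function with $\Gamma'(r)=\beta^2\E\,\Phi_{xx}(r,X_r)^2$. By the optimality conditions of \cite{Chen,JT}, $\Gamma(r)=r$ and $\Gamma'(r)\le1$ on the support of $\zeta$, and $q_*<1$. For $r\ge q_*$ we have $\Phi_x(r,x)=\tanh x$.

Let $S_v$ be the Markov kernel that sends $x$ to $x+v\mathsf s+\sqrt v\,g$. Here $\mathsf s=\pm1$ has mean $\tanh x$, and $g$ is an independent standard Gaussian. If $\gamma_v$ is the centered Gaussian density of variance $v$, then
\[
S_v(x,dx')=e^{-v/2}\,\frac{\cosh x'}{\cosh x}\,\gamma_v(x'-x)\,dx' .
\]
So $S_v$ is injective on probability measures, and for $r\ge q_*$ the kernel $S_{\beta^2(1-r)}$ carries the law of $X_r$ to that of $X_1$.

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
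Replace $\nu_N$ by $\nu_N\bar P_{\tau_N}$, where $\tau_N\to0$ slowly. By Lemma~\ref{lem:stat} the new sequence is locally stationary. Its relative entropy is no larger, and its $W$-distance from the old one is at most $\tau_N$. So the mean changes by $o(\sqrt N)$, and the covariance changes by $o(N)$ in trace norm. It suffices to treat the new sequence. By Lemma~\ref{lem:fields} and the entropy inequality, the empirical distribution of the $y_i$ under $\nu_N$ converges in probability to the law of $X_1$.

Fix a Lipschitz function $f$ and apply Theorem~\ref{thm:core} with $\omega=N^{-1}\sum_if(m_i)$. Neither $\hat q$ nor $\omega$ depends on the site. So, given $(\mathsf q,\mathsf w)$, the variable $\mathsf y$ has the law of $X_1$, and $\mathsf m^2$ has mean $\mathsf q$. By Theorem~\ref{thm:core}, $S_{\mathsf v}$ carries the conditional law of $\mathsf x$ to that of $X_1$. On the event $\mathsf q\ge q_*$, injectivity shows that $\mathsf x$ has the law of $X_{\mathsf q}$, and so $\mathsf q=\Gamma(\mathsf q)$. By Lemma~\ref{lem:fixed}, $\mathsf q\le q_*$ almost surely.

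On the other hand, $|\nu_N(\hat m)-m|=o(\sqrt N)$ by Lemma~\ref{lem:stat}. Hence
\[
\|\hat m-m\|^2=\E\,\nu_N(\hat q)-q_*+o(1).
\]
It follows that $\mathsf q=q_*$ almost surely, and that \eqref{eq:erg} holds along the subsequence. Every subsequence has such a further subsequence, so Theorem~\ref{thm:main} gives \eqref{eq:main1} and \eqref{eq:main2}. It also follows that
\[
\mathsf w=\E[f(\mathsf m)\mid\mathsf q,\mathsf w]=\E f(\tanh X_{q_*}).
\]
That is, the empirical distribution of the $m_i$ converges in probability to the law of $\tanh X_{q_*}$.

By Lemma~\ref{lem:hess}, the spectral distribution of $\cH(m)$ therefore converges to $\rho_*$. The Hermitian part of $G_\eta(m)$ has eigenvalues $\lambda/(\lambda^2+\eta^2)$, where $\lambda$ runs over the spectrum of $\cH(m)$. By Lidskii's inequality, the $L^1$-Wasserstein distance between the spectral distributions of two symmetric matrices is at most $1/N$ times the trace norm of their difference. Sending $\eta\to0$ in \eqref{eq:main2} gives the limiting spectrum of $\Cov(\nu_N)$.

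To describe $\rho_*$ near zero we use \eqref{eq:sub}, with the law of $\chi_*$ in place of the empirical law. It reads
\[
z=(1-\beta^2\E\chi_*^2)\,w-\beta^2\E\chi_*^3\,w^2+O(w^3),\qquad g(z)=\E\chi_*+\beta^{-2}(w-z).
\]
Here $\beta^2\E\chi_*^2=\Gamma'(q_*)\le1$, so $w\to0$ as $z\uparrow0$. If the inequality is strict, then $g$ is analytic at $z=0$, and the support of $\rho_*$ avoids zero. In the case of equality, $w$ is an analytic function of $\sqrt{-z}$ with leading term $-\sqrt{-z/(\beta^2\E\chi_*^3)}$. Near zero, $\rho_*$ then has a density asymptotic to
\[
\frac{\sqrt\lambda}{\pi\beta^3\sqrt{\E\chi_*^3}} .
\]
This gives \eqref{eq:tail}. The limiting law has infinite second moment, so $N^{-1}\Tr\Cov(\nu_N)^2\to\infty$, for the original sequence as well.

Finally, the support of $\zeta$ is an interval, by \cite[Theorem 1.1]{Lop0} for $h=0$, $\beta>1$, and by \cite[Theorem 1.1]{Loph} for $h>0$. In the remaining case $\zeta=\delta_0$. If the interval is not a point, then $\Gamma(r)=r$ on it, which forces $\Gamma'(q_*)=1$.
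\end{proof}

\appendix
\section{Appendix}

\subsection{A gradient estimate for Glauber dynamics}

The following is a discrete Bakry--\'Emery computation; see \cite{BGL} for the method.

\begin{lem}\label{lem:grad}
If $\|J\|_{\op}\le3\beta$, then for every field and every $f$,
\[
|\nabla P_tf|^2\le e^{Kt}P_t|\nabla f|^2,\qquad K=K(\beta).
\]
\end{lem}

\begin{proof}
Let $p_j=(1-\sigma_j\tanh y_j)/2$ be the rate at which spin $j$ flips, and put $A_{ij}=\partial_i\tanh y_j$. Then $A_{ij}=J_{ij}\sech^2y_j+O(J_{ij}^2)$, so $\|A\|_{\op}\le K$. Since $\sech^2y_j\le4p_j$, we also have $|A_{ij}|\le Kp_j|J_{ij}|$. The product rule gives
\[
\partial_iLf=L\partial_if-\partial_if+\sum_jA_{ij}(\partial_jf-2\sigma_i\partial_i\partial_jf).
\]
Using $L(g^2)-2gLg=4\sum_jp_j(\partial_jg)^2$, we get
\begin{align*}
L|\nabla f|^2-2\nabla f\cdot\nabla Lf&\ge4\sum_{i,j}p_j(\partial_i\partial_jf)^2-2\|A\|_{\op}|\nabla f|^2-4\sum_{i,j}|A_{ij}||\partial_if||\partial_i\partial_jf|\\
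&\ge-2\|A\|_{\op}|\nabla f|^2-\sum_i(\partial_if)^2\sum_j\frac{A_{ij}^2}{p_j}\ge-K|\nabla f|^2 .
\end{align*}
Hence $e^{Ku}P_u|\nabla P_{t-u}f|^2$ is nondecreasing in $u$.
\end{proof}

\subsection{The spectrum of the TAP Hessian}

For $m\in[-1,1]^N$ put $\chi_i=1-m_i^2$ and $D=\diag(\chi_i)$. A bar denotes the average over $i$. Let $\rho_m$ be the free convolution of the empirical law of $\chi_i^{-1}+\beta^2\bar\chi$ with the semicircle law of variance $\beta^2$. Sites with $\chi_i=0$ contribute mass at infinity. By \cite{Pastur,Biane}, the transform $g(z)=\int(\lambda-z)^{-1}d\rho_m$ is determined by
\begin{equation}\label{eq:sub}
g=\overline{\frac\chi{1-\chi w}},\qquad w=z+\beta^2(g-\bar\chi),\qquad\text{so that}\qquad z=\varphi(w):=w-\beta^2w\,\overline{\frac{\chi^2}{1-\chi w}} .
\end{equation}
The uniformity in item 2 below follows an idea of Subag \cite{Subag}.

\begin{lem}\label{lem:hess}
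Let $0<\eta'<\eta\le1$. The constants below depend only on $\beta$.
\begin{enumerate}
\item If $\|J\|_{\op}\le3\beta$, then $\|(D\cH(m)-\ii\eta D)^{-1}\|_{\op}\le K/\eta$ and
\[
\|G_\eta(m)-G_\eta(m')\|_{\tr}\le K\eta^{-2}\sqrt N\,|m-m'| .
\]
\item For continuous $f$ vanishing at infinity, $\sup_m|N^{-1}\Tr f(\cH(m))-\int f\,d\rho_m|\to0$ in probability.
\item Up to errors that tend to zero in probability uniformly in $m$,
\begin{gather*}
\frac1N\|\eta G_\eta\|_{\HS}^2\le\eta,\qquad\frac1N\|G_\eta-G_{\eta'}\|_{\tr}\le K\sqrt\eta,\\
\frac1N\operatorname{Re}\Tr G_\eta\le1-q(m)-\beta^{-2}(\Pl(m)-1)_+ .
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
By continuity we may assume that all $\chi_i>0$. We have
\[
(D\cH-\ii\eta D)^{-1}=G_\eta D^{-1}=I-G_\eta\big((\beta^2\bar\chi-\ii\eta)I-J\big).
\]
This gives the first bound in item 1. For the second, write $G=G_\eta(m)$ and $G'=G_\eta(m')$. The resolvent identity gives
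\[
G-G'=GD^{-1}(D-D')D'^{-1}G'+\beta^2(\bar\chi'-\bar\chi)GG',
\]
and $\|D-D'\|_{\tr}\le2\sqrt N|m-m'|$.

For item 2, it suffices by the Stone--Weierstrass theorem to take $f(\lambda)=(\lambda-z)^{-1}$ with $z\notin\R$. Along any deterministic sequence of points $m$, the expectation of the difference tends to zero by Pastur's theorem \cite{Pastur}. As a function of the standardized couplings, $N^{-1}\Tr f(\cH(m))$ has Lipschitz constant $O(1/N)$. So a fixed deviation has probability at most $e^{-cN^2}$. Take a union bound over a grid of small fixed mesh in the cube, which has $e^{O(N)}$ points. The continuity estimate in item 1 holds for any nonreal $z$, and it extends the bound to all $m$.

For item 3, note that $\varphi$ is concave on $(-\infty,1)$, with $\varphi(0)=0$ and $\varphi'(0)=1-\Pl(m)$. Let $w_0\le0$ be its smallest zero. Then $\varphi$ maps $(-\infty,w_0)$ onto $(-\infty,0)$ with positive derivative. So $g$ is analytic on the negative axis, and $\rho_m$ is supported on $[0,\infty]$. If $\Pl(m)>1$, then $w_0<0$ and
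\[
1=\beta^2\,\overline{\frac{\chi^2}{1-\chi w_0}}\ge\frac{\Pl(m)}{1+|w_0|}.
\]
In all cases, therefore,
\begin{equation}\label{eq:g0}
\int\frac{d\rho_m}\lambda=g(0-)=\bar\chi+\frac{w_0}{\beta^2}\le\bar\chi-\frac{(\Pl(m)-1)_+}{\beta^2}.
\end{equation}

Put $u=\chi/(1-\chi w)$. Then $\varphi'=1-\beta^2\overline{u^2}$ and $\varphi''=-2\beta^2\overline{u^3}$. By Jensen's inequality, $\varphi''\le-1/(\sqrt2\beta)$ wherever $\varphi'\le1/2$. It follows that the solution of $\varphi(w)=-\eta$ lies within $K\sqrt\eta$ of $w_0$. Since $g$ is $1$-Lipschitz in $w\le0$,
\[
\int\Big|\frac1{\lambda-\ii\eta}-\frac1\lambda\Big|\,d\rho_m\le\sqrt2\int\frac{\eta\,d\rho_m}{\lambda(\lambda+\eta)}=\sqrt2\,\big(g(0-)-g(-\eta)\big)\le K\sqrt\eta .
\]
Item 3 follows from item 2, this bound, \eqref{eq:g0}, and the inequality $\lambda/(\lambda^2+\eta^2)\le1/\lambda$ together with $\eta^2/(\lambda^2+\eta^2)\le\eta/\lambda$.
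\end{proof}

\subsection{Local fields and the top of the Parisi measure}

The next lemma is a version of Guerra's bound \cite{Guerra} that includes a function of the local fields. Related estimates for products of spins appear in \cite{AL}.

\begin{lem}\label{lem:fields}
Let the field be constant, and let $\phi$ be bounded with bounded first and second derivatives. For each $\eps>0$ there is $c>0$ such that, with probability tending to one,
\[
\mu_N\Big(\Big|\frac1N\sum_i\phi(y_i)-\E\phi(X_1)\Big|>\eps\Big)\le e^{-cN}.
\]
\end{lem}

\begin{proof}
Let $\zeta'$ be a finitely supported measure with atoms at $0$ and $1$. Let $(v_\alpha)$ be the corresponding Ruelle cascade, with overlaps $Q=Q_{\alpha\alpha'}$; see \cite[Chapters 2 and 3]{PanBook}. Let $Z_i(\alpha)$ and $Y(\alpha)$ be independent centered Gaussian fields with covariances $\beta^2Q$ and $\beta^2Q^2/2$. For $a\in[0,1]$ and $|\lambda|\le1$ put
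\begin{gather*}
H_a(\sigma,\alpha)=\sqrt a\Big(\frac12\sigma\cdot J\sigma+\sqrt N\,Y(\alpha)\Big)+\sum_i\sigma_i\big(h+\sqrt{1-a}\,Z_i(\alpha)\big),\\
\Psi(a)=\E\log\sum_{\sigma,\alpha}v_\alpha\exp\Big(H_a+\lambda\sum_i\phi(\partial_iH_a)\Big).
\end{gather*}
Up to a constant, which cancels below, the $a$-derivative of the covariance of $H_a$ is
\[
\mathcal D=\frac{N\beta^2}2\big(R(\sigma,\sigma')-Q\big)^2 .
\]
Let $\ell$ be the linear functional $f\mapsto f+\lambda\sum_i\phi'(\partial_iH_a)\,\partial_if$, evaluated at a given replica. Gaussian integration by parts gives
\[
2\Psi'(a)=\E\Big\langle(\ell^1\otimes\ell^1)\mathcal D+\lambda\sum_i\phi''(\partial_iH_a)\,\partial_i\partial_i'\mathcal D-(\ell^1\otimes\ell^2)\mathcal D\Big\rangle .
\]
Here $\langle\cdot\rangle$ is the interpolating Gibbs average, $\partial'_i$ acts on $\sigma'$, and the middle term is evaluated on the diagonal at the first replica.

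Each of $\partial_i\mathcal D$, $\partial_i'\mathcal D$ and $\partial_i\partial_i'\mathcal D$ is $O(|R-Q|+1/N)$. For $i\ne j$ we have $\partial_i\partial_j'\mathcal D=O(1/N)$. On the diagonal $R=Q=1$. Therefore
\[
2\Psi'(a)\le N\,\E\Big\langle-\frac{\beta^2}2(R-Q)^2+K|\lambda||R-Q|\Big\rangle+K\lambda^2N+K\le K\lambda^2N+K .
\]

At $a=0$ the sites decouple, and $\Psi(0)=N\Phi_\lambda(0,h)$. Here $\Phi_\lambda$ solves the Parisi equation for $\zeta'$ with terminal condition $\log2\cosh+\lambda\phi$. The linearized equation is the backward equation of the diffusion $X'$ associated with $\zeta'$. So the first derivative of $\Phi_\lambda(0,h)$ at $\lambda=0$ is $\E\phi(X'_1)$. The second derivative is a Gibbs variance, and is at most $\sup\phi^2$. At $a=1$ the field $Y$ splits off and contributes the usual correction term of the Parisi functional. Letting $\zeta'\to\zeta$ and using the Parisi formula \cite{TalParisi}, we obtain
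\[
\limsup_N\frac1N\E\log\mu_N\big(e^{\lambda\sum_i\phi(y_i)}\big)\le\lambda\,\E\phi(X_1)+K\lambda^2 .
\]
The logarithm is a $K\sqrt N$-Lipschitz function of the standardized couplings, so it concentrates at scale $\sqrt N$. Markov's inequality, with small $\lambda$ of both signs, completes the proof.
\end{proof}

\begin{lem}\label{lem:fixed}
For all $\beta>0$ and $h\ge0$, the equation $\Gamma(r)=r$ has no solution in $(q_*,1]$.
\end{lem}

\begin{proof}
First let $h=0$, and take $r>q_*$. By Girsanov's theorem and It\^o's formula, the law of $(X_u)_{u\le r}$ has density
\[
\exp\Big(\Phi(r,X_r)-\int\Phi(u,X_u)\,\zeta(du)\Big)
\]
with respect to the law of $\beta B$. The function $\Phi(u,\cdot)$ is even and convex. By Pr\'ekopa's theorem, $X_r$ has density $\cosh(x)f_r(x)$ with $f_r$ even and log-concave. Then $\Gamma'(r)=\beta^2(\sech^3*f_r)(0)$, and the even log-concave function $\sech^3*f_r$ is largest at zero. For $r'>r$ and $v=\beta^2(r'-r)$ we have $f_{r'}=e^{-v/2}f_r*\gamma_v$. Thus $\Gamma'(r')\le e^{-v/2}\Gamma'(r)$. Since $\Gamma(q_*)=q_*$ and $\Gamma'(q_*)\le1$, the claim follows.

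Now let $h>0$, so that $q_*>0$. We follow the argument by which Lopatto excludes gaps in the support. Put $g(r)=\Gamma(r)-r\Gamma'(r)$. His inequality \cite[Theorem 2.3]{Loph}, applied on $(q_*,1)$ where the distribution function of $\zeta$ equals one, states that
\[
g(r)\le0\ \text{ and }\ \Gamma''(r)=0\quad\Longrightarrow\quad\Gamma'''(r)>0 .
\]
Suppose that the largest fixed point $r_1$ of $\Gamma$ exceeds $q_*$. Since $\Gamma(1)<1$, we have $\Gamma'(r_1)\le1$. So $g\ge0$ at both $q_*$ and $r_1$. On the other hand $(\Gamma(r)/r)'=-g(r)/r^2$, so $g(r)/r^2$ has integral zero over $[q_*,r_1]$. Hence $g$ attains a nonpositive minimum at an interior point. There $g'=-r\Gamma''=0$ and $g''=-r\Gamma'''\ge0$, a contradiction.
\end{proof}

\end{document}
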